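\documentclass[10pt]{article}
\usepackage{amssymb,amsmath,amsthm}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{corollary}{Corollary}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{definition}{Definition}[section]
\theoremstyle{remark}
\newtheorem{remark}{Remark}[section]

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\Rel}{\mathcal{R}}
\newcommand{\Ca}{\mathfrak{C}}
\newcommand{\Tor}{\operatorname{Tor}}
\newcommand{\End}{\operatorname{End}}
\newcommand{\Hom}{\operatorname{Hom}}

\begin{document}

\title{A Kan--Thurston theorem for groups of type $F_\infty$}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that every connected CW complex $X$ with finitely many cells in each dimension receives an acyclic map from the classifying space of a group $G$ of type $FP_\infty$. The group can be chosen of type $F_\infty$ if and only if $X$ has a recursively enumerable model. The same characterization holds for the properties $FP_n$ and $F_n$, $n\geq 2$. We also prove that a countable perfect group with finitely generated homology groups embeds, by a homology isomorphism, into a group of type $FP_\infty$, and into a group of type $F_\infty$ if it is recursively presented. The infinite genus mapping class group of Funar and Kapoudjian, which carries the stable homology of the mapping class groups, is therefore an instance of a general phenomenon. Our groups are extensions of a labelled Thompson group by direct limits of amalgamated products.

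\vspace{0.2cm}
\noindent 2020 MSC Classification: 20J05, 20F65, 55P20, 19D06, 20F10.

\noindent Keywords: Kan--Thurston theorem, plus construction, finiteness properties, stable homology, Thompson groups, Higman embedding.
\end{abstract}

\section{Introduction}

\subsection{Statements of the main results}

The stable mapping class group $\Gamma_\infty$ is not finitely generated, although each of its homology groups is. Funar and Kapoudjian (\cite{FK}) embedded it into a finitely generated mapping class group $\M$ of a surface of infinite genus, without changing the rational homology. It was later shown in \cite{ABFPW}, using the acyclicity of Thompson's group $V$ (\cite{SW}), that $\M$ is of type $F_\infty$ and has the integral homology of $\Gamma_\infty$. Thus the infinite loop space of Madsen and Weiss (\cite{MW}) is the plus construction of a group of type $F_\infty$. Other spaces of infinite dimension arise in this way from Thompson-like groups, such as homotopy quotients of free loop spaces (\cite{GS}) and further infinite loop spaces (\cite{SW,Li}). In each case the space is dictated by the geometry of the group.

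This raises the question of which spaces can occur. Without finiteness conditions, all connected spaces do, by the theorem of Kan and Thurston (\cite{KT}). Finite complexes come from groups with a finite classifying space (\cite{BDH,Ma,Le1}). For complexes of infinite dimension these constructions add new generators in every dimension, and they do not even produce finitely generated groups. The homology of finitely presented groups was studied by Baumslag, Dyer and Miller (\cite{BDM}), who showed that it is recursively presented and realized a large class of such sequences of abelian groups. Nabutovsky and Weinberger (\cite{NW}) continued this study, and also discuss realization by plus constructions of finitely presented groups.

We answer the question for all the finiteness properties at once. A space is \emph{of type $F_n$} if it is homotopy equivalent to a CW complex with finite $n$-skeleton. For $n=\infty$ this means finitely many cells in each dimension. A simplicial complex is \emph{enumerable} if its vertices are natural numbers and its set of simplices is recursively enumerable. Our first result is:

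\begin{theorem}\label{main}
Let $2\leq n\leq\infty$, and let $X$ be a connected countable CW complex with finitely presented fundamental group.
\begin{enumerate}
\item There are a group $G$ of type $FP_n$ and an acyclic map $BG\to X$ if and only if $X$ is of type $F_n$.
\item There are a group $G$ of type $F_n$ and an acyclic map $BG\to X$ if and only if $X$ is of type $F_n$ and is homotopy equivalent to an enumerable complex.
\end{enumerate}
\end{theorem}

\noindent An acyclic map $BG\to X$ identifies $X$ with a plus construction of $BG$. It induces isomorphisms in homology with any local coefficients on $X$, and in every generalized cohomology theory. So the cup products and the cohomology operations of a group of type $F_\infty$ are those of an arbitrary enumerable space of type $F_\infty$.

Theorem \ref{main} is deduced from an embedding theorem, which is the general form of the inclusion $\Gamma_\infty\subset\M$. A presentation on countably many generators is called \emph{enumerable} if its set of relators is recursively enumerable.

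\begin{theorem}\label{embed}
Let $2\leq n\leq \infty$. Let $K$ be a countable group and $K_0$ a perfect normal subgroup. Assume that the plus construction $X$ of $BK$ with respect to $K_0$ is of type $F_n$. Then $K$ is a subgroup of a group $G$ of type $FP_n$ such that $BK\to X$ extends to an acyclic map $BG\to X$.

If $K$ has an enumerable presentation in which the words representing elements of $K_0$ form a recursively enumerable set, then $G$ can be chosen of type $F_n$.
\end{theorem}

\noindent In particular, every perfect group with an enumerable presentation and finitely generated homology groups embeds into a group of type $F_\infty$ by a homology isomorphism. This applies to $\Gamma_\infty$, to ${\rm SL}(\infty,\Z)$ and to ${\rm Sp}(2\infty,\Z)$, and it uses no geometric property of these groups. Here are some consequences of Theorem \ref{main}.

\begin{corollary}\label{cor}
\begin{enumerate}
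\item The spaces $BU$ and $K(A,m)$, with $A$ finitely generated abelian and $m\geq2$, are plus constructions of groups of type $F_\infty$. In particular there is a group of type $F_\infty$ whose integral cohomology ring is the ring $\Z[c_1,c_2,\ldots]$ of all universal Chern classes.
\item Every graded commutative $\Q$-algebra $A^*$ with $A^0=\Q$, $A^1=0$ and all $A^k$ of finite dimension is the rational cohomology algebra of a group of type $FP_\infty$.
\item Every sequence $(A_k)_{k\geq1}$ of finitely generated abelian groups is the integral homology of a group of type $FP_\infty$. It is the homology of a group of type $F_\infty$ if and only if the $A_k$ have presentations that can be enumerated uniformly in $k$.
\end{enumerate}
\end{corollary}

The case where $X$ is a point deserves a comment. Every group $\Gamma$ embeds into an acyclic group $V(\Gamma)$, which is recalled below. So this case of Theorem \ref{embed} contains the higher analogues of the embedding theorems of Higman (\cite{Hi}) and Leary (\cite{Le2}). These were open until recently (see \cite{FZ}), and were proved by Bartholdi and Mikhailov (\cite{BM}) and, for type $F_\infty$, by OpenAI (\cite{OAI}). Their statements give no control of the map induced in homology, and we do not use them. The point of the present paper is to remove the obstructions to finiteness while keeping the whole homotopy type of $X$.

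\vspace{0.2cm}\noindent
The construction is roughly as follows. The obstructions to the finiteness properties of a group $H$ lie in the homology of its Rips complexes. One cannot kill them outright, since this would kill homology classes of $H$ as well. Instead we embed $H$, by a homology isomorphism, into a twisted double $\Delta(H)$ in which the lowest obstructions become \emph{invariant} under a normal subgroup. Invariant obstructions are detected by the homology of $X$, where they are finite by hypothesis. We then iterate $\Delta$ along a directed poset $\Omega$, on which an acyclic labelled Thompson group $Q$ acts with finitely many orbits of $m$-tuples for each $m$. The result is a group $W$ and a split extension
\[1\to W\to G\to Q\to 1 .\]
It is the analogue of the sequence $1\to P\M\to\M\to V\to1$ of \cite{FK}. The kernel carries the homology, and the quotient provides the finiteness.

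Several ingredients are borrowed. The additivity of homology classes under commuting homomorphisms is the principle behind the mitotic groups of \cite{BDH}. We claim no novelty for killing an obstruction by a finite diagram of such homomorphisms (Section \ref{diagram}), a device which to our understanding is close to those behind \cite{BM,OAI}. Finite orthogonality diagrams without group-valued measures go back to \cite{Na}. Conjugating a subgroup to the graph of a homomorphism is part of Higman's rope trick (\cite{Hi}), and the argument with direct products in Lemma \ref{compare} is Brown's (\cite{Br2}).

\subsection{Definitions}

\subsubsection{Labelled Thompson groups}

Let $\Ca=\{0,1\}^{\N}$ be the Cantor set, with its usual action of Thompson's group $V$ (see \cite{CFP}). The group $V$ is simple and finitely presented. For each $k$, it acts transitively on the ordered partitions of $\Ca$ into $k$ nonempty clopen sets, with stabilizers isomorphic to $V^k$. We fix a finite generating set $Y_0$ of $V$.

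\begin{definition}
For a group $E$, let $C(E)$ be the group of locally constant maps $\Ca\to E$. The \emph{labelled Thompson group} is $V(E)=C(E)\rtimes V$. For $e\in E$ and a clopen set $d$, the map equal to $e$ on $d$ and to $1$ elsewhere is denoted $e_d$. We identify $E$ with the group of constant maps, so that $E\times V\subset V(E)$.
\end{definition}

\noindent We use two known theorems.
\begin{itemize}
\item[(V1)] The group $V(E)$ is acyclic for every group $E$ (Palmer and Wu, \cite[Theorem A]{PW}). For $V$ itself this is due to \cite{SW}.
\item[(V2)] If $E$ is of type $F_\infty$, then so is $V(E)$ (\cite[Theorem 0.1]{WWZZ}).
\end{itemize}
Throughout the paper, $c=0\Ca$ denotes the left half of $\Ca$. Choose $w_0,w_1\in V$ with $w_0c=00\Ca$ and $w_1c=01\Ca$. The next lemma is standard.

\begin{lemma}\label{VE}
\begin{enumerate}
\item The group $V(E)$ is the quotient of the free product of $E_c\cong E$ and $V$ by the relations
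\[[x,a_c]=1,\qquad [w_0a_cw_0^{-1},\,w_1b_cw_1^{-1}]=1,\qquad a_c=w_0a_cw_0^{-1}\cdot w_1a_cw_1^{-1},\]
where $a,b$ range over a generating set of $E$, and $x$ over a finite generating set of the stabilizer of $c$ in $V$.
\item If $e\in E$ and $1\neq v\in V$, then $ev$ normally generates $V(E)$.
\end{enumerate}
\end{lemma}

\begin{proof}
In the quotient $\Gamma$ described in (1), the relations hold for all $a,b\in E$. The first relation shows that $e_d=we_cw^{-1}$ is well defined for each proper nonempty clopen set $d=wc$. By transitivity on partitions, $e_d$ commutes with $e'_{d'}$ and $e_{d\cup d'}=e_de_{d'}$ whenever $d,d'$ are nonempty, disjoint and do not cover $\Ca$. Each partition into $k\geq3$ pieces thus gives a homomorphism $E^k\to\Gamma$, compatibly with refinement. We obtain a $V$-equivariant homomorphism $C(E)\to\Gamma$, and hence an inverse of $\Gamma\to V(E)$.

For (2), we have $[ev,w]=[v,w]$ for $w\in V$, so the normal closure of $ev$ contains $V$. Modulo $V$, all the $e'_d$ with $d$ proper and nonempty are equal. The third relation then forces them to be trivial.
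\end{proof}

\subsubsection{Acyclic maps and $V$-groups}

A map $Z\to X$ of connected CW complexes is \emph{acyclic} if its homotopy fibre has the homology of a point. Equivalently, it induces an isomorphism in homology with coefficients in $\Z\pi_1X$. In that case $\pi_1Z\to\pi_1X$ is onto with perfect kernel, and $X$ is the plus construction of $Z$ with respect to this kernel (see \cite{HH}).

Fix a group $\pi$, and consider groups equipped with a homomorphism to $\pi$. A homomorphism over $\pi$ is a \emph{$\pi$-isomorphism} if it induces an isomorphism on $H_*(-,\Z\pi)$. The Hochschild--Serre spectral sequence and the Mayer--Vietoris sequence give the following two facts.
\begin{itemize}
\item[(H1)] If $A$ is acyclic and maps trivially to $\pi$, then $H\to A\rtimes H$ and $H\to H*A$ are $\pi$-isomorphisms.
\item[(H2)] If $H\subset H'$ is a $\pi$-isomorphism and $H\subset H''$ is any inclusion over $\pi$, then $H''\to H''*_HH'$ is a $\pi$-isomorphism.
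\end{itemize}

\begin{definition}
A \emph{$V$-group} is a group $H$ with an injective homomorphism $\alpha:V\to H$. We denote by $H^\circ$ the normal closure of $\alpha(V)$, and set $\overline H=H/H^\circ$.

An inclusion $H\subset H'$ compatible with $\alpha$ is an \emph{equivalence} if it induces an isomorphism $\pi=\overline H\to\overline{H'}$ and is a $\pi$-isomorphism.

The $V$-group $H$ is \emph{$n$-finite} if $\pi=\overline H$ is finitely presented and $C_*(BH,\Z\pi)$ is chain homotopy equivalent to a complex of free $\Z\pi$-modules which are finitely generated in degrees $\leq n$.
\end{definition}

\noindent Note that $H_*(H,\Z\overline H)=H_*(H^\circ)$, and that equivalences preserve $n$-finiteness.

\section{The twisted double of a $V$-group}

\subsection{A diagram of commuting homomorphisms}\label{diagram}

Let $I$ be a set and $\Theta\subset I^3$. A function $\mu$ from $I$ to an abelian group is \emph{additive} if $\mu(r)=\mu(p)+\mu(q)$ for all $(p,q,r)\in\Theta$. A \emph{realization} of $(I,\Theta)$ on a group $H$ is a family of homomorphisms $i_p:H\to\Gamma$, $p\in I$, into a common group, such that
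\begin{equation}\label{real}
[i_p(h),i_q(h')]=1,\qquad i_r(h)=i_p(h)\,i_q(h)
\end{equation}
for all $(p,q,r)\in\Theta$ and $h,h'\in H$. It suffices to check (\ref{real}) on generators of $H$.

\begin{lemma}\label{measure}
There are a finite set $I$, an element $o\in I$ and a set $\Theta\subset I^3$ such that:
\begin{enumerate}
\item every additive function on $I$ vanishes at $o$;
\item on every group $H$ there is a realization of $(I,\Theta)$ by injective homomorphisms.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\ell$ be a prime. For an $\F_\ell$-algebra, consider the abelian group generated by symbols $[p]$, one for each nonzero idempotent $p$, subject to $[p+q]=[p]+[q]$ whenever $pq=qp=0$.

We first show that $\ell[e_{11}]=\ell[e_{22}]$ for the algebra $M_3(\F_\ell)$. Its idempotents of rank one are the maps $v\otimes f:x\mapsto f(x)v$ with $f(v)=1$. Fix $f$ and $0\neq a\in\ker f$, and set
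\[D(v)=[(v+a)\otimes f]-[v\otimes f].\]
Let $b\in\ker f$ be independent of $a$. Choose a linear form $g$ with $g(a)=1$ and $g(v)=g(b)=0$. For $v'=v$ and for $v'=v+b$ we have
\[v'\otimes f+a\otimes g=(v'+a)\otimes f+a\otimes(g-f),\]
and each side is a sum of two orthogonal idempotents. Hence
\[D(v)=[a\otimes g]-[a\otimes(g-f)]=D(v+b).\]
Such vectors $b$ generate the additive group $\ker f$, so $D$ is constant. Summing over $v,v+a,\ldots,v+(\ell-1)a$ gives $\ell D=0$. Thus $\ell[v\otimes f]$ does not depend on $v$ when $f$ is fixed. By transposition it does not depend on $f$ when $v$ is fixed. The sequence $e_1\otimes e_1^*$, $e_1\otimes(e_1^*+e_2^*)$, $e_2\otimes(e_1^*+e_2^*)$, $e_2\otimes e_2^*$ proves the claim.

Now let $\mathbb V_\ell$ be an $\F_\ell$-vector space of countably infinite dimension, and work in $\End(\mathbb V_\ell)$. Three pairwise orthogonal idempotents of infinite rank are the diagonal matrix units of a subalgebra $M_3(\F_\ell)$. Their symbols therefore agree after multiplication by $\ell$. Take four such idempotents $p_1,\ldots,p_4$, and apply this to $(p_1,p_2,p_3)$ and to $(p_1+p_2,p_3,p_4)$. We get $\ell[p_1]=\ell[p_2]=\ell[p_3]=\ell[p_1]+\ell[p_2]$, so that $\ell[p_1]=0$.

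This identity follows from finitely many relations. Let $\Theta_\ell$ be the finite set of their triples $(p,q,p+q)$, and let $I_\ell$ consist of $p_1$ and the idempotents in these triples. Let $I$ be the union of $I_2$ and $I_3$, with the two elements $p_1$ identified to one element $o$, and let $\Theta=\Theta_2\cup\Theta_3$. An additive function satisfies $2\mu(o)=3\mu(o)=0$, which proves (1).

For (2), the injective homomorphisms $h\mapsto(1-p)\otimes1+p\otimes h$ realize $(I_\ell,\Theta_\ell)$ in the group of units of $\End(\mathbb V_\ell)\otimes\F_\ell[H]$. Amalgamate the two groups of units along the copies of $H$ indexed by $o$.
\end{proof}

\begin{definition}
Let $N(H)$ be the group obtained from $H$ by adding generators $u_p$, $p\in I\setminus\{o\}$, and imposing (\ref{real}) on the homomorphisms $i_p(h)=u_phu_p^{-1}$, where $u_o=1$. We write $i=i_o:H\to N(H)$.
\end{definition}

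\noindent The homomorphism $i$ is injective. Indeed, the homomorphisms of an injective realization become conjugate in an iterated HNN extension of their target, and $N(H)$ maps to this extension.

\subsection{The group $\Delta(H)$ and its homology}

Let $H$ be a $V$-group and let $i:H\to N$ be any injective homomorphism. Set
\[E=N*\langle s\rangle*\langle t\rangle,\]
where $s$ and $t$ have infinite order. Let $h\in H$ act on $E$ by fixing $N$ and $s$ and sending $t$ to $i(h)^{-1}t$. This is a left action. It induces an action on $V(E)$ which is trivial on $V$, and we set
\[\Lambda=V(E)\rtimes H.\]
In $\Lambda$, for each clopen set $d$ and each $h\in H$, we have
\begin{equation}\label{rope}
t_d\,h\,t_d^{-1}=i(h)_d\,h .
\end{equation}
Set $y=tst^{-1}\in E$, and define two homomorphisms $V\to\Lambda$ by
\[\beta(v)=y\,\alpha(v)\,y^{-1},\qquad \varepsilon(v)=\bigl(t\,i(\alpha(v))\,t^{-1}\bigr)\,v\in E\times V .\]
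The image of $\varepsilon$ lies in $V(E)$, and it normally generates $V(E)$ by Lemma \ref{VE}.

\begin{lemma}\label{free}
The homomorphism $({\rm id},\beta,\varepsilon):H*V*V\to\Lambda$ is injective.
\end{lemma}

\begin{proof}
Its image lies in $(E\rtimes H)\times V$, so it suffices to prove injectivity after projecting to $E\rtimes H$. By (\ref{rope}), this group is the HNN extension of $(N*\langle s\rangle)\times H$ in which $t$ conjugates $H$ onto the graph $\{i(h)h\}$. The subgroup $M=i\alpha(V)*\langle s\rangle$ meets $H$ trivially. The subgroup $H$ meets the graph trivially, because $i$ is injective. By Britton's lemma, $H$ and $tMt^{-1}$ generate their free product
\[H*V_1*\langle y\rangle,\qquad V_1=t\,i\alpha(V)\,t^{-1}.\]
In this group $H$, $y\alpha(V)y^{-1}$ and $V_1$ generate a free product.
\end{proof}

\begin{definition}
Let $\Lambda'=V(E)'\rtimes H$ be a second copy of $\Lambda$, whose elements and maps are written with primes. The \emph{twisted double} is the amalgamated product
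\[\Delta(H,i)=\Lambda*_{H*V*V}\Lambda'\]
in which the two copies of $H$ are identified, and $\beta=\varepsilon'$, $\varepsilon=\beta'$. When $N=N(H)$ we write $\Delta(H)$.
\end{definition}

\noindent The purpose of the twist is the relation
\begin{equation}\label{twist}
\alpha(v)=y^{-1}\,\varepsilon'(v)\,y\qquad(v\in V).
\end{equation}
It places $\alpha(V)$ in the subgroup generated by $V(E)$ and $V(E)'$.

\begin{proposition}\label{equiv}
The inclusion $H\subset\Delta(H,i)$ is an equivalence of $V$-groups.
\end{proposition}

\begin{proof}
Let $\pi=\overline H$. The projection $\Lambda\to H\to\pi$ kills $\beta(V)$ and $\varepsilon(V)$, and likewise for $\Lambda'$. These projections therefore define a homomorphism $\Delta(H,i)\to\pi$. The normal closure of $\alpha(V)$ contains $\beta'(V)=\varepsilon(V)$, hence $V(E)$, and similarly $V(E)'$. So $\overline{\Delta(H,i)}=\pi$.

By (V1) and (H1), the inclusions of $H$ into $H*V*V$, $\Lambda$ and $\Lambda'$ are $\pi$-isomorphisms. Then so is $H*V*V\subset\Lambda$, and (H2) concludes the proof.
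\end{proof}

\subsection{A presentation of $\Delta(H)$}

\begin{proposition}\label{pres}
There are a finite set $Y$, and a finite set $\Rel$ of words $\rho(\xi,\eta)$ in the letters $Y\cup Y_0\cup\{\xi,\eta\}$, with the following property. For each $V$-group $H$ and each generating set $\A$ of $H$, the group $\Delta(H)$ is obtained from $H$ by adding the generators $Y$ and the relations
\[\rho(a,b)=1\qquad(\rho\in\Rel,\ a,b\in\A),\]
where a letter $v\in Y_0$ is read as $\alpha(v)\in H$.
\end{proposition}

\begin{proof}
The set $Y$ consists of the generators of $V\subset V(E)$, the elements $s_c$, $t_c$, $(u_p)_c$, and their primed copies. The group $E$ is generated by $i(\A)$, $s$, $t$ and the $u_p$. Present $V(E)$ by Lemma \ref{VE}, and $\Lambda$ as a semidirect product. Apart from the relations of $H$, there are relations of two kinds:
\begin{enumerate}
\item the relators of $H$, rewritten in the letters $i(a)_c$;
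\item the relations of $V$, the relations (\ref{real}), those of Lemma \ref{VE}, and those giving the action of each $a\in\A$ on the generators of $V(E)$.
\end{enumerate}
The relations of the second kind are obtained from a fixed finite list by substituting at most two elements of $\A$. They include $[a,i(b)_c]=1$ and $t_cat_c^{-1}=i(a)_ca$. These imply (\ref{rope}), with $d=c$, for every word $h$ in $\A$. So the relations of the first kind are redundant. We can also eliminate the generators $i(a)_c=t_cat_c^{-1}a^{-1}$.

The amalgamation adds the relations $\beta(v)=\varepsilon'(v)$ and $\varepsilon(v)=\beta'(v)$ for $v\in Y_0$. These are fixed words in $Y\cup Y_0$. Indeed $i(\alpha(v))_c=t_c\alpha(v)t_c^{-1}\alpha(v)^{-1}$, and each $e\in E$ equals $e_c\cdot we_cw^{-1}$, where $w\in V$ exchanges the two halves of $\Ca$.
\end{proof}

\subsection{A Higman embedding which preserves homology}

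\begin{proposition}\label{higman}
Let $K$ be a finitely generated, recursively presented and $2$-finite $V$-group. Then there is an equivalence from $K$ into a finitely presented $V$-group.
\end{proposition}

\begin{proof}
By Higman's theorem (\cite{Hi}) there is an embedding $i:K\to N$ with $N$ finitely presented. In view of Proposition \ref{equiv}, it suffices to show that $\Delta(K,i)$ is finitely presented.

Write $K=\Phi/R$ with $\Phi$ free of finite rank, and lift each $\alpha(v)$, $v\in Y_0$, to $\tilde v\in\Phi$. Let $M$ be the normal closure of the $\tilde v$ in $\Phi$. Then $MR$ is the kernel of $\Phi\to\pi=\overline K$. Let $\widetilde\Delta$ be the quotient of
\[(V(E)\rtimes\Phi)*_\Phi(V(E)'\rtimes\Phi)\]
by the relations $y\tilde vy^{-1}=\varepsilon'(v)$ and $y'\tilde vy'^{-1}=\varepsilon(v)$, for $v\in Y_0$. This group is finitely presented, by Lemma \ref{VE}, and $\Delta(K,i)$ is its quotient by the normal closure of $R$.

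In $\widetilde\Delta$, the image of $R$ commutes with $V(E)$ and $V(E)'$, and therefore with each $\tilde v$. As $R$ is normal in $\Phi$, it commutes with $M$. Since $\pi$ is finitely presented, there is a finite set $R_0\subset R$ such that $MR$ is the normal closure of $M\cup R_0$.

Next, the $\Z\pi$-module $R/[R,MR]$ is finitely generated. To see this, build $BK$ on the presentation complex of $\Phi/R$, and let $C=C_*(BK,\Z\pi)$. Then $C_1$ is finitely generated and
\[C_2/\partial C_3\cong\Z\pi\otimes_{\Z K}R_{\rm ab}=R/[R,MR].\]
By $2$-finiteness, the identity of $C$ is chain homotopic, by some homotopy $\chi$, to a map that factors through a chain map $\psi:D\to C$ with $D_2$ finitely generated. Hence $C_2=\psi(D_2)+\chi(C_1)+\partial C_3$, which proves the claim. Let $R_1\subset R$ be a finite set of module generators.

In the quotient of $\widetilde\Delta$ by $R_0\cup R_1$, the images of $M$ and $MR$ coincide. Thus $[R,MR]$ dies there, and then so does $R$. This quotient is $\Delta(K,i)$.
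\end{proof}

\section{The coarse homology of the twisted double}

\subsection{Classes of Lipschitz homomorphisms}

A \emph{marked group} is a group $H$ with a generating set, possibly infinite. It carries the left invariant word metric. For an integer $r\geq1$, the \emph{Rips complex} $P_rH$ is the simplicial set of tuples $(h_0,\ldots,h_k)$ with all mutual distances at most $r$. It is connected, and $H$ acts freely on it.

A direct system $(A_r)$ of abelian groups is \emph{essentially zero} if for each $r$ the map $A_r\to A_{r'}$ vanishes for some $r'$. Such systems are closed under subsystems, quotients and extensions. We say that $H$ is \emph{coarsely acyclic below $k$} if the systems $\widetilde H_j(P_rH)$ are essentially zero for all $j<k$.

Fix $k\geq1$. For marked groups $H$ and $\Gamma$, set
\[\mathbf M_k(H,\Gamma)=\varprojlim_r\,\varinjlim_{r'}\,\Hom\bigl(H_k(P_rH),H_k(P_{r'}\Gamma)\bigr).\]
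This is a $\Z\Gamma$-module, through left translation on $P_{r'}\Gamma$. A Lipschitz map $\varphi:H\to\Gamma$ has a class $[\varphi]\in\mathbf M_k(H,\Gamma)$. Two maps at bounded distance have the same class, by the usual prism homotopy. As $\gamma\varphi(h)\gamma^{-1}$ stays at bounded distance from $\gamma\varphi(h)$, we obtain
\begin{equation}\label{conj}
[\gamma\varphi\gamma^{-1}]=\gamma\,[\varphi]\qquad(\gamma\in\Gamma).
\end{equation}
A homomorphism is Lipschitz as soon as it is bounded on the generating set.

\begin{lemma}\label{add}
Assume that $H$ is coarsely acyclic below $k$. If $\varphi,\psi:H\to\Gamma$ are Lipschitz homomorphisms with commuting images, then their pointwise product satisfies $[\varphi\cdot\psi]=[\varphi]+[\psi]$.
\end{lemma}

\begin{proof}
Give $H\times H$ the supremum metric, so that $P_r(H\times H)=P_rH\times P_rH$. The homomorphism $(h,h')\mapsto\varphi(h)\psi(h')$ is Lipschitz. It is therefore enough to prove that the class of the diagonal of $H$ is the sum of the classes of the two inclusions $H\to H\times H$.

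The difference takes values in the kernel of $H_k(P_rH\times P_rH)\to H_k(P_rH)^2$, which is naturally isomorphic to $\widetilde H_k(P_rH\wedge P_rH)$. By the K\"unneth formula, this group is naturally an extension of the groups $\Tor(\widetilde H_a,\widetilde H_b)$, $a+b=k-1$, by the groups $\widetilde H_a\otimes\widetilde H_b$, $a+b=k$. Each term has a factor of degree less than $k$. The kernels thus form an essentially zero system.
\end{proof}

\subsection{The invariance property}

\begin{proposition}\label{invar}
Let $H$ be a $V$-group, marked by $\A$ and coarsely acyclic below $k$. Mark $\Delta(H)$ by $\A\cup Y$, and let $j:H\to\Delta(H)$ be the inclusion. Then $\alpha(V)$ fixes the class $[j]\in\mathbf M_k(H,\Delta(H))$.
\end{proposition}

\begin{proof}
For $p\in I$ define $\varphi_p(h)=i_p(h)_c$. By (\ref{rope}),
\[\varphi_p(a)=(u_p)_c\;t_cat_c^{-1}a^{-1}\;(u_p)_c^{-1}\qquad(a\in\A),\]
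so $\varphi_p$ is Lipschitz. The $\varphi_p$ form a realization of $(I,\Theta)$. The function $p\mapsto[\varphi_p]$ is additive by Lemma \ref{add}, and Lemma \ref{measure} gives $[\varphi_o]=0$. Now (\ref{conj}), (\ref{rope}) and Lemma \ref{add} yield
\[t_c\,[j]=[\varphi_o\cdot j]=[\varphi_o]+[j]=[j].\]
The subgroups $V$, $N(H)_c$ and $\langle s_c\rangle$ of $V(E)$ commute with $H$, so they fix $[j]$ by (\ref{conj}). Together with $t_c$ they generate $V(E)$. Hence $V(E)$ fixes $[j]$, and by symmetry so does $V(E)'$. We conclude by (\ref{twist}).
\end{proof}

\section{The group $G$ and its finiteness properties}

In this section $K$ is a finitely generated $n$-finite $V$-group, with $2\leq n\leq\infty$. We fix a finite generating set $\A_K$ of $K$, and set $\pi=\overline K$.

\begin{theorem}\label{core}
There is a group $G$ over $\pi$, of type $FP_n$, which contains $K$ and is such that $K\subset G$ is a $\pi$-isomorphism. If $K$ is finitely presented, then $G$ is of type $F_n$.
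\end{theorem}

\subsection{The poset $\Omega$ and the group $Q$}

Let $\mathbb D$ be the set of dyadic rationals in $(0,1)$. Thompson's group $F$ acts transitively on the increasing $k$-tuples of $\mathbb D$, with stabilizers isomorphic to $F^{k+1}$ (\cite{CFP}). It is of type $F_\infty$ (\cite{BG}).

\begin{definition}
Let $\Omega$ be the set of locally constant maps $\Ca\to\mathbb D$. We write $f<f'$ if $f(x)<f'(x)$ for all $x\in\Ca$. The group $Q=V(F)$ acts on this strictly ordered set by
\[(\gamma v\cdot f)(x)=\gamma(x)\bigl(f(v^{-1}x)\bigr)\qquad(\gamma\in C(F),\ v\in V).\]
\end{definition}

\noindent The group $Q$ is acyclic and of type $F_\infty$, by (V1) and (V2). For a poset $S$ and $f\in S$, we write $S_{<f}$ and $S_{\leq f}$ for the corresponding lower sets.

\begin{lemma}\label{omega}
\begin{enumerate}
\item The group $Q$ is transitive on $\Omega$ and has finitely many orbits on each $\Omega^m$.
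\item The pointwise stabilizer $Q_S$ of a finite set $S\subset\Omega$ is of type $F_\infty$.
\item Each finite subset of $\Omega$ lies in some $\Omega_{<f}$, and each poset $\Omega_{<f}$ is isomorphic to $\Omega$.
\end{enumerate}
\end{lemma}

\begin{proof}
Given $(f_1,\ldots,f_m)$, partition $\Ca$ into nonempty clopen sets $c_\tau$ according to the order type $\tau$ of $(f_1(x),\ldots,f_m(x))$. Applying an element of $C(F)$, we may assume that on each $c_\tau$ the tuple is a fixed constant tuple of type $\tau$. Since $V$ is transitive on partitions, the orbit depends only on the set of types that occur. This proves (1).

An element $\gamma v$ fixes such a tuple exactly when $v$ preserves each $c_\tau$ and $\gamma(x)$ fixes the $k_\tau$ values of the tuple, for all $x\in c_\tau$. The stabilizer is therefore $\prod_\tau V(F^{k_\tau+1})$, and (2) follows from (V2).

Finally, a constant close to $1$ bounds any given finite set, and $f\mapsto2f$ is an isomorphism $\Omega_{<1/2}\to\Omega$. Together with transitivity this gives (3).
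\end{proof}

\subsection{Generators and homology of $G$}

\begin{definition}
For a strictly ordered set $S$, let $\A(S)=\A_K\sqcup(Y\times S)$. The marked group $W(S)$ is obtained from $K$ by adding the generators $Y\times S$ and the relations
\[\rho_f(a,b)=1\qquad\bigl(f\in S,\ \rho\in\Rel,\ a,b\in\A(S_{<f})\bigr).\]
Here $\rho_f$ is the word $\rho$ of Proposition \ref{pres}, with $Y$ replaced by $Y\times\{f\}$.
\end{definition}

\begin{lemma}\label{WS}
The map $K\to W(S)$ is an equivalence of $V$-groups. Moreover $W(S_{\leq f})=\Delta(W(S_{<f}))$ for each $f\in S$.
\end{lemma}

\begin{proof}
For finite $S$, we prove by induction on $|S|$ that $W(S')\to W(S)$ is an equivalence for every lower set $S'\subset S$. If $S'\neq S$, choose a maximal element $f$ of $S$ outside $S'$. By Proposition \ref{pres}, the group $W(S)$ is the pushout of
\[W(S\setminus\{f\})\longleftarrow W(S_{<f})\longrightarrow\Delta(W(S_{<f})).\]
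The first map is an equivalence by induction, and the second by Proposition \ref{equiv}. So the pushout is an amalgamated product, and $W(S\setminus\{f\})\to W(S)$ is an equivalence by (H2). By induction $W(S')\to W(S\setminus\{f\})$ is also an equivalence.

In general $W(S)$ is the direct limit of the groups $W(S_0)$ over the finite subsets $S_0\subset S$. Each map $K=W(\emptyset)\to W(S_0)$ is an equivalence, and this passes to the limit. The last assertion now follows from Proposition \ref{pres}.
\end{proof}

\begin{definition}
Set $W=W(\Omega)$ and $\A=\A(\Omega)$. The group $Q$ acts on $W$ by fixing $K$ and permuting $Y\times\Omega$. We define $G=W\rtimes Q$, and map it to $\pi=\overline W$ by killing $Q$.
\end{definition}

\begin{proposition}\label{Ghom}
The inclusion $K\subset G$ is a $\pi$-isomorphism. The group $G$ is finitely presented if $K$ is.
\end{proposition}

\begin{proof}
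The kernel of $G\to\pi$ is $W^\circ\rtimes Q$. By Lemma \ref{WS}, the map $H_*(K^\circ)\to H_*(W^\circ)$ is an isomorphism. Since $Q$ fixes $K$, it acts trivially on $H_*(W^\circ)$. As $Q$ is acyclic, the Hochschild--Serre spectral sequence gives $H_*(W^\circ)\cong H_*(W^\circ\rtimes Q)$.

Fix $f\in\Omega$. The group $G$ is generated by $K$, $Q$ and $Y\times\{f\}$. Besides the relations of $K$ and $Q$, it needs the following ones: $Q$ commutes with $K$, the stabilizer $Q_{\{f\}}$ commutes with $Y\times\{f\}$, and one relation $\rho_{f'}(a,b)=1$ from each $Q$-orbit. Each of the latter involves at most three elements of $\Omega$. By Lemma \ref{omega}, finitely many relations suffice.
\end{proof}

\subsection{A complex on which $G$ acts}

The stabilizers of the simplices of $P_rW$ in $G$ are hard to describe, so we decorate the simplices with words. Let $L_r$ be the semi-simplicial set whose $k$-simplices are the tuples $(w_0,\ldots,w_k)$ of elements of $W$, together with, for all $a<b$, a word $u_{ab}$ in $\A^{\pm1}$ of length at most $r$ which represents $w_a^{-1}w_b$. Set $L_\infty=\bigcup_rL_r$. The group $G$ acts on $L_r$: the subgroup $W$ translates the vertices, and $Q$ acts on the vertices and on the letters.

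\begin{lemma}\label{Lr}
\begin{enumerate}
\item The complex $L_\infty$ is contractible.
\item For finite $r$, the complex $L_r$ has finitely many $G$-orbits of simplices in each dimension. Each stabilizer is conjugate to some $Q_S$ with $S$ finite.
\item Forgetting the words gives a $W$-equivariant chain homotopy equivalence $C_*(L_r)\to C_*(P_rW)$, compatible with increasing $r$.
\end{enumerate}
\end{lemma}

\begin{proof}
Choosing a word for each vertex allows us to cone off any finite subcomplex of $L_\infty$ to the vertex $1$. This gives (1).

Every simplex is a translate of one with $w_0=1$. Such a simplex is determined by its words, and its stabilizer is $Q_S$, where $S$ is the set of elements of $\Omega$ that occur in them. The number of letters is bounded in terms of $k$ and $r$. So (2) follows from Lemma \ref{omega}.

For (3), choose a shortest word for each element of $W$. Labelling the edges by these words gives a $W$-equivariant section $\sigma$ of the forgetful map. Given a labelled simplex, label $(w_0,\ldots,w_a,w_a,\ldots,w_k)$ by keeping the given words among the first $a+1$ vertices, and using the chosen words on all other edges. The alternating sum over $a$ is an equivariant chain homotopy between the identity and the composite of the forgetful map with $\sigma$.
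\end{proof}

The group $W^\circ$ acts freely on $P_rW$, and the union of the quotients $P_rW/W^\circ$ is a model of $BW^\circ$. The next lemma is where the finiteness hypothesis on $K$ enters.

\begin{lemma}\label{compare}
For finite $k\leq n$, the map $H_k(P_rW/W^\circ)\to H_k(W^\circ)$ is onto when $r$ is large. For $k<n$, its kernels form an essentially zero system.
\end{lemma}

\begin{proof}
By Lemma \ref{Lr} we may work with the chain complexes $C^r=C_*(L_r/W^\circ)$, $r\leq\infty$. They are complexes of modules over $R=\Z[G/W^\circ]=\Z[\pi\times Q]$. For finite $r$, each term of $C^r$ is a finite sum of modules $\Z[(\pi\times Q)/Q_S]$. It is therefore of type $FP_\infty$.

Let $L^K\subset L_\infty$ be the subcomplex with vertices in $K$ and words in $\A_K$. It is contractible, $K$ acts freely on it, and $Q$ acts trivially. By Lemma \ref{WS}, the $R$-linear map $C_*(L^K/K^\circ)\to C^\infty$ is a quasi-isomorphism. Since $K$ is $n$-finite, $C^\infty$ is quasi-isomorphic over $R$ to a complex whose terms in degrees $\leq n$ are finite sums of copies of $\Z\pi=\Z[(\pi\times Q)/Q]$. These terms are of type $FP_\infty$ as well.

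Write $\prod$ for the product of countably many copies. For a complex $C$ of $R$-modules in nonnegative degrees, there is a natural map defined on hyperhomology,
\[\theta_k(C):\Tor_k^R\Bigl(\prod R,\,C\Bigr)\longrightarrow\prod H_k(C).\]
If a module $M$ is of type $FP_\infty$, then $(\prod R)\otimes_RM=\prod M$ and the higher Tor groups vanish (see \cite[VIII.4]{Br1}). Consequently, if the terms of $C$ in degrees $\leq n$ are of type $FP_\infty$, then $\theta_k(C)$ is bijective for $k<n$ and onto for $k=n$. This conclusion is invariant under quasi-isomorphism, so it holds for $C^\infty$. For finite $r$, all the maps $\theta_k(C^r)$ are bijective. As Tor commutes with direct limits, the map
\[\varinjlim_r\prod H_k(C^r)\longrightarrow\prod H_k(C^\infty)\]
is bijective for $k<n$ and onto for $k=n$.

If no $H_k(C^r)$ mapped onto $H_k(C^\infty)$, we could choose $x_r$ outside the image for each $r$, and the sequence $(x_r)$ would contradict surjectivity. If the kernels were not essentially zero, then for some $r$ and all $m\geq r$ there would be $x_m\in H_k(C^r)$ which dies in $H_k(C^\infty)$ but not in $H_k(C^m)$. The sequence $(x_m)$ would contradict injectivity.
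\end{proof}

\subsection{Proof of Theorem \ref{core}}

\begin{proposition}\label{coarse}
The marked group $W$ is coarsely acyclic below $n$.
\end{proposition}

\begin{proof}
It is coarsely acyclic below $1$. Let $1\leq k<n$, and assume that $W$ is coarsely acyclic below $k$. We show that the system $H_k(P_rW)$ is essentially zero.

\vspace{0.2cm}\noindent
\emph{Step 1. For each $r$ there is $r'$ such that $H_k(P_rW)\to H_k(P_{r'}W)$ factors through the coinvariants $H_k(P_rW)_{W^\circ}$.}

For $f\in\Omega$ set $U_f=W(\Omega_{<f})$. By Lemma \ref{omega}(3), the marked group $U_f$ is isomorphic to $W$, so it is coarsely acyclic below $k$. By Lemma \ref{WS}, the map $U_f\to W$ factors through a $1$-Lipschitz homomorphism $\Delta(U_f)\to W$. Apply Proposition \ref{invar} to the finitely many elements $v\in Y_0$. We find $r'\geq r$ such that each $\alpha(v)$ acts trivially on the image of $H_k(P_rU_f)$ in $H_k(P_{r'}W)$. The same $r'$ works for all $f$. Indeed $Q$ is transitive on $\Omega$, and it acts on $W$ by isometric automorphisms which fix $\alpha(V)$.

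A cycle of $P_rW$ has finitely many vertices. The bounds on their distances are witnessed by finitely many words and relations, which involve only a finite subset of $\Omega$. So the cycle comes from $P_rU_f$ for some $f$. Hence $\alpha(V)$ acts trivially on the whole image of $H_k(P_rW)$ in $H_k(P_{r'}W)$. This image is a $\Z W$-submodule, so the elements acting trivially on it form a normal subgroup of $W$. That subgroup contains $W^\circ$, as claimed.

\vspace{0.2cm}\noindent
\emph{Step 2. The system $H_k(P_rW)_{W^\circ}$ is essentially zero.}

Consider the spectral sequences
\[E^2_{a,b}=H_a\bigl(W^\circ,H_b(P_rW)\bigr)\Longrightarrow H_{a+b}(P_rW/W^\circ),\]
which are natural in $r$. We work in the quotient of the category of direct systems by the essentially zero ones. There the rows $0<b<k$ vanish, and we obtain an exact sequence
\[H_{k+1}(P_rW/W^\circ)\to H_{k+1}(W^\circ)\to H_k(P_rW)_{W^\circ}\to H_k(P_rW/W^\circ)\to H_k(W^\circ).\]
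Since $k+1\leq n$, Lemma \ref{compare} says that the first map is an epimorphism and the last one is a monomorphism. So the middle term vanishes.

\vspace{0.2cm}\noindent
Given $r$, Step 2 provides $r_1$ such that $H_k(P_rW)\to H_k(P_{r_1}W)_{W^\circ}$ is zero. By Step 1 applied to $r_1$, the map $H_k(P_rW)\to H_k(P_{r'}W)$ is zero for some $r'$.
\end{proof}

We can now apply Brown's criterion (\cite[Theorem 2.2]{Br2}), in the following form. Suppose that a group acts on a contractible complex with cell stabilizers of type $FP_\infty$. Suppose that this complex is an increasing union of invariant subcomplexes, each with finitely many orbits of cells in every dimension. Then the group is of type $FP_n$ if and only if the reduced homology groups of these subcomplexes form essentially zero systems in degrees less than $n$.

By Lemmas \ref{omega} and \ref{Lr} and Proposition \ref{coarse}, the filtration $(L_r)$ satisfies these conditions. Hence $G$ is of type $FP_n$. A finitely presented group of type $FP_n$ is of type $F_n$ (\cite[VIII.7]{Br1}). Together with Proposition \ref{Ghom}, this proves Theorem \ref{core}. \qed

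\section{The plus constructions of groups of type $F_n$}

\subsection{Proof of Theorem \ref{embed}}

We first pass from a countable group to a finitely generated $V$-group. Let $K$, $K_0$ and $X$ be as in Theorem \ref{embed}, and set $\pi=K/K_0=\pi_1X$. This group is finitely presented, since $n\geq2$.

\begin{lemma}\label{seed}
There is a finitely generated $V$-group $K_1$ with $\overline{K_1}=\pi$, and an injective $\pi$-isomorphism $K\to K_1$. Under the enumerability hypothesis of Theorem \ref{embed}, the group $K_1$ is recursively presented.
\end{lemma}

\begin{proof}
We begin with a countable acyclic group $J$ and a surjection $\delta:J\to K_0$, following Heller (\cite{He}). The first generation of generators has one element for each word representing an element of $K_0$, and $\delta$ maps it to that element. For each generator $x$ already constructed, write
\[\delta(x)=\prod_{l=1}^m[g_l,g_l'],\qquad m\geq1,\quad g_l,g'_l\in K_0.\]
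Add generators $x_l,x_l'$ of the next generation, with $\delta(x_l)=g_l$ and $\delta(x_l')=g'_l$, and the relation $x=\prod_l[x_l,x_l']$. The resulting group $J$ is a direct limit of free groups along maps that vanish on $H_1$. It is therefore acyclic.

Embed $J$ into a finitely generated group $B$ (\cite{HNN}). With $V(B)'$ a second copy of $V(B)$, set
\[K_1=\bigl(K\times V(B)\bigr)*_{J\times V}V(B)'.\]
The two embeddings of $J\times V$ are $(x,v)\mapsto(\delta(x),xv)$ and $(x,v)\mapsto(xv)'$. Let $\alpha$ be the inclusion of the common copy of $V$. Map $K_1$ to $\pi$ by killing $V(B)$ and $V(B)'$. The groups $J\times V$ and $V(B)$ are acyclic, so $K\subset K_1$ is a $\pi$-isomorphism by (H1) and (H2).

The relations $\delta(x)\,x=x'$ show that $K_0$ lies in the subgroup generated by $V(B)$ and $V(B)'$. Hence $K_1$ is generated by these two finitely generated groups and by lifts of finitely many generators of $\pi$. By Lemma \ref{VE}(2), it also follows that $K_1^\circ$ contains $V(B)$, $V(B)'$ and $K_0$. So $\overline{K_1}=\pi$.

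Under the enumerability hypothesis, the commutator expressions can be found by a search. Then $J$ has an enumerable presentation, and $\delta$ is computable on its generators. The embedding of \cite{HNN} is effective, and so is the presentation of Lemma \ref{VE}. Thus $K_1$ has an enumerable presentation. Being finitely generated, it is recursively presented.
\end{proof}

The complex $C_*(BK_1,\Z\pi)$ is chain homotopy equivalent to $C_*(X,\Z\pi)$, so $K_1$ is $n$-finite. Under the enumerability hypothesis, we first replace $K_1$ by a finitely presented $V$-group, using Proposition \ref{higman}. In both cases Theorem \ref{core} then gives a group $G$ of the required type, such that $K\subset G$ is a $\pi$-isomorphism.

Realize $BK$ as a subcomplex of $BG$. The homomorphism $G\to\pi$ allows us to extend $BK\to X$ over the relative $2$-skeleton. The further obstructions lie in the groups $H^{k+1}(BG,BK;\pi_kX)$, $k\geq2$. These vanish, because $C_*(BG,BK;\Z\pi)$ is a free complex with zero homology, hence contractible. The extension $BG\to X$ induces an isomorphism on homology with coefficients in $\Z\pi$. It is therefore acyclic. \qed

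\subsection{Proof of Theorem \ref{main}}

We need an effective form of the Kan--Thurston theorem. The construction is Maunder's (\cite{Ma}), with $V(-)$ used to build the cones.

\begin{lemma}\label{KT}
Let $X$ be a connected countable simplicial complex. There are a countable group $K$ and an acyclic map $BK\to X$. If $X$ is enumerable, then $K$ has an enumerable presentation in which the words representing elements of $\ker(K\to\pi_1X)$ form a recursively enumerable set.
\end{lemma}

\begin{proof}
We define a complex $Z(\sigma)$ for each simplex $\sigma$, by induction on the dimension. For a subcomplex $X'$, we let $Z(X')$ be the union of the $Z(\sigma)$ with $\sigma\subset X'$. If $\dim\sigma\leq1$, set $Z(\sigma)=\sigma$. Otherwise $Z(\partial\sigma)$ is connected, with fundamental group $\Gamma_\sigma$, say. Let $Z(\sigma)$ be the mapping cylinder of a map $Z(\partial\sigma)\to BV(\Gamma_\sigma)$ which induces the inclusion $\Gamma_\sigma\subset V(\Gamma_\sigma)$.

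We claim that for finite complexes $X''\subset X'$, the components of $Z(X')$ are aspherical and $Z(X'')\to Z(X')$ is $\pi_1$-injective at each base point. This follows by induction on the number of simplices of $X'$. We may assume $X''\neq X'$, and we remove a maximal simplex $\sigma$ of $X'$ which is not in $X''$. If $\dim\sigma\geq2$, then $Z(X')$ is the union of $Z(X'\setminus\sigma)$ and $Z(\sigma)$ along $Z(\partial\sigma)$. These three spaces are aspherical, and both inclusions are $\pi_1$-injective. So the union is aspherical, and its fundamental group is an amalgamated product. The case $\dim\sigma\leq1$ is clear.

Hence $Z(X)=BK$ for a countable group $K$. Choose a map $Z(X)\to X$ which is the identity on the $1$-skeleton of $X$ and sends each $Z(\sigma)$ into $\sigma$. Each $Z(\sigma)$ is acyclic by (V1). By the Mayer--Vietoris sequence with local coefficients, the map is acyclic.

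If $X$ is enumerable, write it as a computable increasing union of finite connected subcomplexes, with compatible maximal trees. The van Kampen theorem and Lemma \ref{VE} compute, by induction, finite presentations of the groups $\Gamma_\sigma$ and $V(\Gamma_\sigma)$. They then yield an enumerable presentation of $K$. Its generators are the edges of $X$ outside the maximal tree, and the generators of the groups $V(\Gamma_\sigma)$. The map to the edge-path group of $X$ keeps the former and kills the latter. As the edge-path presentation is enumerable, so is the set of words in the kernel.
\end{proof}

The conditions of Theorem \ref{main} are thus sufficient: apply Theorem \ref{embed} to the group $K$ of Lemma \ref{KT}, with $K_0=\ker(K\to\pi_1X)$.

Conversely, let $BG\to X$ be acyclic, with $G$ of type $FP_n$. Then $C_*(X,\Z\pi_1X)$ is chain homotopy equivalent to a complex of free modules which are finitely generated in degrees $\leq n$. Since $\pi_1X$ is finitely presented, $X$ is of type $F_n$ by Wall's finiteness criterion (\cite{Wa}).

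Assume moreover that $G$ is finitely presented. As in Lemma \ref{Lr}(1), a model of $BG$ is the semi-simplicial set whose $k$-simplices are the families $(u_{ab})_{0\leq a<b\leq k}$ of words in the generators such that $u_{ab}u_{bd}=u_{ad}$ holds in $G$. This set is recursively enumerable. Its second barycentric subdivision is therefore an enumerable complex. The kernel of $G\to\pi_1X$ is the normal closure of finitely many elements. So the plus construction $X$ is obtained by attaching finitely many cells of dimensions $2$ and $3$. After simplicial approximation, this adds finitely many simplices, and the complex remains enumerable. \qed

\subsection{Proof of Corollary \ref{cor}}

(1) These spaces are simply connected with finitely generated homology groups, so they are of type $F_\infty$. The standard simplicial model of $K(A,m)$ is computable. The space $BU$ is a mapping telescope of Grassmannians. Triangulations of semialgebraic sets and simplicial approximations of semialgebraic maps can be computed (see \cite{BPR}), so this telescope has an enumerable model.

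(2) By \cite{Qu}, the algebra $A^*$ is the rational cohomology of a simply connected space. We approximate this space rationally by a CW complex, attaching finitely many cells in each dimension, and apply Theorem \ref{main}(1).

(3) For the first assertion, let $X$ be a wedge of finite Moore complexes $M(A_k,k)$. If $G$ is of type $F_\infty$, then $BG$ has an enumerable model. Listing its cycles and boundaries gives presentations of the $H_k(G)$ uniformly in $k$, as was known from \cite{BDM}.

Conversely, suppose that such presentations are given. For $k\geq2$, write $A_k$ as the direct limit of a computable sequence of finitely presented abelian groups. Smith normal forms give finite simplicial Moore complexes in degree $k$ for these groups. Simplicial maps inducing the successive homomorphisms exist after subdivision, and can be found by a search. Their telescope is a Moore space $M(A_k,k)$, which is enumerable uniformly in $k$. It is simply connected and $A_k$ is finitely generated, so it is homotopy equivalent to a finite complex whose cells, apart from the base point, have dimension $k$ or $k+1$. The wedge of these spaces and of a finite complex $M(A_1,1)$ satisfies the conditions of Theorem \ref{main}(2). \qed

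\begin{remark}
The groups we construct contain $V$, so they have torsion and infinite cohomological dimension. They also surject onto $V$, as $\M$ does. We do not know whether the group in Theorem \ref{main}(1) can be chosen simple.
\end{remark}

\end{document}
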